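# A 4-Approximation for Generalized Min-Sum Set Cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** In generalized min-sum set cover, one orders the vertices of a hypergraph to minimize the total cover time of its edges, where an edge $e$ is covered once $k_e$ of its vertices have appeared. We give a deterministic polynomial-time 4-approximation algorithm. The best previous ratio was 4.509, and no constant ratio below 4 is possible unless P = NP. The result therefore settles the approximability of the problem.

## 1. Introduction

An instance of *generalized min-sum set cover* (GMSSC) consists of a set $V$ of $n$ vertices and a family of edges $e\subseteq V$. Each edge has an integer requirement $1\le k_e\le |e|$ and a rational weight $w_e\ge0$. For an ordering of $V$, let $\operatorname{cov}(e)$ be the position at which the $k_e$-th vertex of $e$ appears. The goal is to minimize $\sum_e w_e\operatorname{cov}(e)$.

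### Previous results

When every $k_e=1$, the problem is min-sum set cover. Feige, Lovász and Tetali [FLT] showed that the greedy algorithm is a 4-approximation in this case. They also showed that achieving ratio $4-\varepsilon$ is NP-hard for every $\varepsilon>0$.

Azar, Gamzu and Yin introduced GMSSC in 2009 under the name *multiple intents re-ranking*. Whether it also admits ratio 4 has remained open.

| Authors | Ratio |
|---|---|
| Azar, Gamzu, Yin [AGY] | logarithmic |
| Bansal, Gupta, Krishnaswamy [BGK] | 485 |
| Skutella, Williamson [SW] | 28 |
| Im, Sviridenko, van der Zwaan [ISZ] | 12.4 |
| Bansal, Batra, Farhadi, Tetali [BBFT] | 4.642 |
| Bhangale, Zhang [BZ] (2026) | 4.509 |

A conjecture in [ISZ] about preemptive schedules would have implied ratio 4, but it was refuted in [BBFT]. That paper also identified 4.509 as the limit of its own approach, and [BZ] reached this limit.

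### The new result

**Theorem 1.** *A deterministic polynomial-time algorithm finds, for every GMSSC instance, an ordering of cost at most 4 times the value of the knapsack-cover linear program. In particular, it is a 4-approximation.*

By [FLT], the constant 4 is optimal unless P = NP.

### Approach and credit

Our starting point is the analysis of adaptive submodular cover by Al-Thani, Cui and Nagarajan [ACN], which refines a method of Im, Nagarajan and van der Zwaan [INZ]. They integrate an algorithm's rate of progress over every *suffix* of continuous time. The rate is bounded below through the gap between the non-completion probabilities of the algorithm and the optimum. The integral is bounded above through the algorithm's non-completion probability at the start of the suffix.

Coverage in GMSSC is not submodular, so we design a rounding algorithm for which a suffix inequality still holds. We use the relaxation of [BGK], which is based on the knapsack-cover inequalities of [CFLP], and independent $\alpha$-point rounding as in [SW]. As in [BBFT], vertices are sampled at rates proportional to their cumulative LP values.

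Here is an informal outline. Let $A(u)$ and $O(u)$ be the weights left uncovered by the algorithm and the LP at sampling time $u$. We maintain a *price* $\Pi$ with $\Pi'=-A$, and advance through the LP solution so that $O\le\Pi/4$. Ratio 4 follows if the price never reaches zero.

Suppose it reaches zero at time $T$, and let $u_0$ be the last earlier time with $\Pi=2A$. On $(u_0,T)$ we have $O<A/2$, so
$$\int_{u_0}^T(A-O)>\tfrac12\int_{u_0}^TA=A(u_0).$$
This would contradict a suffix inequality $\int_{u_0}^T(A-O)\le A(u_0)$.

For sampling alone, that inequality is false. We show that it becomes true if each vertex is selected outright one time unit before sampling would make its selection certain (Section 4). The price does not always pay for selecting that early. A potential argument shows that the resulting delays cost less than the slack in the displayed inequality (Section 5).

## 2. The algorithm

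Write $W=\sum_e w_e$, assume $W>0$, and let $a^+=\max(a,0)$.

### The relaxation

The LP has variables $x_v(s),y_e(s)\in[0,1]$ for $s=0,\dots,n$. They indicate that $v$ is placed, or that $e$ is covered, within the first $s$ positions. The constraints are
$$0=x_v(0)\le x_v(1)\le\dots\le x_v(n)=1,\qquad \sum_v x_v(s)=s,\qquad y_e(n)=1,$$
$$\sum_{v\in e\setminus B}x_v(s)\ge(k_e-|B|)\,y_e(s)\qquad\text{for all }B\subseteq e\text{ with }|B|<k_e.\tag{KC}$$
The objective is to minimize
$$\mathrm{LP}=\sum_{s=0}^{n-1}O(s),\qquad\text{where }O(s)=\sum_e w_e(1-y_e(s)).$$
Every ordering gives a feasible solution of the same cost. The inequalities (KC) can be separated by sorting, so an optimal solution can be found in polynomial time. Fix one. Note that $O(0)=W$, $O(n)=0$ and $\mathrm{LP}\le nW$.

### The rounding

Set
$$C=4+\frac1{2n},\qquad \delta=\frac14-\frac1C=\frac1{32n+4}.$$
The *budget* of vertex $v$ at price $p$ is
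$$b_v(p)=\sum_{s=1}^n\bigl(x_v(s)-x_v(s-1)\bigr)\min\{p,\ C\,O(s-1)\}.$$
For $F\in[0,1]^V$, let $R$ contain each vertex $v$ independently with probability $F_v$, and put
$$A(F)=\sum_e w_e\Pr\bigl[|R\cap e|<k_e\bigr].$$

The following deterministic process starts with $F=0$ and $\Pi_0=2W$. Round $i=0,1,2,\dots$ has three steps.

1. **Buy.** While some $v$ with $F_v<1$ satisfies
$$(1-F_v)\max\{A(F),\Pi_i/2\}\le b_v(\Pi_i),$$
set $F_v=1$ for one such $v$.
2. **Record.** Put
$$F^i=F,\qquad A_i=A(F),\qquad h_i=\max\{A_i,\Pi_i/2\},\qquad s_i=\min\{s: C\,O(s)\le\Pi_i\}.$$
3. **Sample.** Replace every $F_v$ by $\min\{1,F_v+\delta x_v(s_i)\}$. Put $\Pi_{i+1}=\Pi_i-\delta h_i$.

The process continues as long as the price is positive. The sequences $\Pi_i,A_i,h_i$ are nonincreasing, and $s_i$ is nondecreasing. By the definition of $s_i$,
$$C\,O(s-1)>\Pi_i\qquad\text{for }1\le s\le s_i.\tag{1}$$
The main work is to prove the following.

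**Proposition 2.** *$\Pi_i>0$ for every $i$.*

The algorithm runs the process until Step 2 records $A_i\le W/(2n)$. It then makes a final update that sets every $F_v$ to 1.

Number the updates of $F$ consecutively, counting each purchase, each sampling step and the final update. Draw independent uniform $\alpha_v\in(0,1]$, and let $T_v$ be the first update after which $F_v\ge\alpha_v$. Order the vertices by $T_v$, breaking ties by a fixed order on $V$.

## 3. Proof of Theorem 1 from Proposition 2

Let $\Delta_{v,r}$ be the increase of $F_v$ in update $r$. Let $A^{(r)}$ be the value of $A(F)$ just before that update. We say that update $r$ *charges* $\Delta_{v,r}A^{(r)}$ to $v$.

**Lemma 3.** *The expected cost of the ordering is at most $W$ plus the sum of all charges.*

*Proof.* Let $T_e$ be the $k_e$-th smallest of the values $T_v$, $v\in e$. Let $(T'_v)$ be an independent copy of $(T_v)$. We have $\Pr[T'_v=r]=\Delta_{v,r}$ and $\sum_e w_e\Pr[T_e\ge r]=A^{(r)}$. The sum of all charges is therefore $\sum_e w_e\sum_v\Pr[T'_v\le T_e]$, and it suffices to prove
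$$\mathbb E\operatorname{cov}(e)\le1+\sum_{v\in V}\Pr[T'_v\le T_e].$$

Clearly $\operatorname{cov}(e)\le k_e+|\{v\notin e:T_v\le T_e\}|$. For $v\notin e$, independence gives $\Pr[T_v\le T_e]=\Pr[T'_v\le T_e]$. This finishes the case $k_e=1$.

If $k_e\ge2$ and $v\in e$, let $S_v$ be the $(k_e-1)$-th smallest of the values $T_{v'}$, $v'\in e\setminus\{v\}$. Then $S_v\le T_e$, and $S_v$ is independent of $T_v$. Each of the first $k_e-1$ vertices of $e$ satisfies $T_v\le S_v$. Hence
$$k_e-1\le\sum_{v\in e}\Pr[T_v\le S_v]=\sum_{v\in e}\Pr[T'_v\le S_v]\le\sum_{v\in e}\Pr[T'_v\le T_e].\qquad\square$$

**The cost.** By (1), the sampling step of round $i$ charges $v$ at most
$$\delta h_i\,x_v(s_i)\le b_v(\Pi_i)-b_v(\Pi_{i+1}).$$
Buying $v$ in round $i$ charges it at most $b_v(\Pi_i)$, and it is never charged again. Budgets stay nonnegative by Proposition 2. So, before the final update, $v$ is charged at most $b_v(2W)$ in total.

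Using $O(0)=W$ and $\mathrm{LP}\le nW$,
$$\sum_v b_v(2W)=\sum_{s=0}^{n-1}\min\{2W,C\,O(s)\}\le2W+C(\mathrm{LP}-W)\le4\,\mathrm{LP}-\tfrac32W.$$
The final update charges at most $n\cdot W/(2n)=W/2$. By Lemma 3, the expected cost is at most $4\,\mathrm{LP}$.

**Running time.** Since $\Pi_{i+1}>0$ and $h_i\ge\Pi_i/2$ for all $i$,
$$A_i\le h_i<\Pi_i/\delta\le 2W(1-\delta/2)^i/\delta.$$
The algorithm therefore stops by round $\lceil(2/\delta)\ln(4n/\delta)\rceil$. The value $A(F)$ is computed exactly by the standard dynamic program for sums of independent Bernoulli variables.

Let $D$ be a common denominator of the LP solution. Every $F_v$ is always an integer multiple of $\delta/D$, so all values $A(F)$ have a common denominator of polynomial bit length. Also, $\Pi_{i+1}$ equals either $\Pi_i-\delta A_i$ or $(1-\delta/2)\Pi_i$. Thus all numbers have polynomial bit length.

**Derandomization.** The $T_v$ are independent and have explicit distributions of polynomial support. Moreover,
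$$\operatorname{cov}(e)=\sum_{v\in V}\mathbf 1[\text{fewer than $k_e$ vertices of $e$ precede }v].$$
Conditional on $T_v$ and on any subset of the other variables, the expectation of the $v$-th term is computed by the same dynamic program. The method of conditional expectations therefore yields an ordering of cost at most $4\,\mathrm{LP}$. $\square$

## 4. A suffix inequality for one edge

Let $e$ be a finite set and $1\le k\le|e|$. Let $X_v$ (for $v\in e$) and $Y$ be step functions from $[0,\infty)$ to $[0,1]$. Assume that each has finitely many steps and is eventually equal to 1, that each $X_v$ is nondecreasing, and that
$$\sum_{v\in e\setminus B}X_v(u)\ge(k-|B|)\,Y(u)\qquad\text{for all }u\text{ and all }B\subseteq e\text{ with }|B|<k.\tag{2}$$
Put
$$z_v(t)=\int_0^tX_v(u)\,du,\qquad c=\int_0^\infty(1-Y(u))\,du.$$

For $0\le t\le g$, choose the elements of $e$ independently. Choose $v$ with probability 1 if $z_v(g)\ge1$, and with probability $z_v(t)$ otherwise. Let $a(t,g)$ be the probability that fewer than $k$ elements are chosen. Thus $t$ is the sampling time, and $g-t$ is how far ahead we look when selecting vertices outright.

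**Lemma 4.** *There is a function $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)\le1+c$ such that*
$$\varphi(t)-\varphi(u)\ge(u-t)\,a(u,u+1)\qquad(0\le t\le u),\tag{E1}$$
$$\varphi(t)\ge\int_t^{t+1}a(\tau,t+1)\,d\tau\qquad(t\ge0),\tag{E2}$$
$$\varphi(t)-\varphi(u)\ge\tfrac12(u-t)\,a(u,t+1)\qquad(0\le t\le u\le t+1).\tag{E3}$$

Property (E1) implies the suffix inequality $\int_0^\infty\bigl(a(u,u+1)-(1-Y(u))\bigr)du\le1$. The other two properties handle lookaheads shorter than 1.

*Proof.* We use one elementary fact. If $N,N'$ are sums of independent Bernoulli variables with parameter vectors $p\le p'$, and $j$ is an integer, then
$$\mathbb E(j-N)^+-\mathbb E(j-N')^+\ge\Pr[N'<j]\sum_v(p'_v-p_v).\tag{3}$$
Indeed, the partial derivative of $\mathbb E(j-N)^+$ in $p_v$ is minus the probability that the other variables sum to less than $j$. Along the segment from $p$ to $p'$, this probability is at least $\Pr[N'<j]$.

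We first construct $\varphi$ on $[c,\infty)$ so that (E1)–(E3) hold for $t\ge c$, and also
$$\varphi(t)\le1,\qquad \varphi(t)-\varphi(u)\ge(u-t)\varphi(u)\qquad(c\le t\le u).\tag{4}$$
Let $B=\{v:z_v(c+1)\ge1\}$. If $|B|\ge k$, then $a(t,g)=0$ for $g\ge c+1$, and $\varphi=0$ works on $[c,\infty)$. Otherwise, put $j=k-|B|\ge1$ and $L=e\setminus B$.

**Step 1: replace each $z_v$ by a line.** Extend $z_v$ by zero to negative arguments. It is convex and piecewise linear, with slopes in $[0,1]$. By (2),
$$f(u):=\sum_{v\in L}z_v(u)-ju\ge-jc\qquad\text{for all real }u.$$
The piecewise linear function $f$ therefore attains its minimum. At a minimizer, choose supporting lines $\ell_v\le z_v$ whose slopes $m_v\in[0,1]$ sum to $j$. Then $\sum_{v\in L}\ell_v(u)\ge j(u-c)$ for all $u$.

A line of slope zero is at most $z_v(0)=0$, so deleting its vertex from $L$ preserves this inequality. Delete all such vertices. Then lower the remaining lines by constants so that
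$$\ell_v\le z_v,\qquad 0<m_v\le1,\qquad\sum_{v\in L}m_v=j,\qquad\sum_{v\in L}\ell_v(u)=j(u-c).$$
In particular, $|L|\ge j$. Define $G_v$ by $\ell_v(G_v)=1$. Since $v\notin B$, we have $G_v>c+1$. Write
$$M(g)=\sum_{v\in L:\,G_v>g}m_v.$$

**Step 2: discard some early sampling.** For $t\ge c$, put
$$U(t)=\{v\in L:G_v>t+1\},\qquad r(t)=j-|L\setminus U(t)|,$$
$$\beta(t)=\sum_{v\in L}\min\{1,\ell_v(t+1)\}-j=\sum_{v\in U(t)}\ell_v(t)+M(t+1)-r(t).\tag{5}$$
The function $\beta$ is nondecreasing, and $\beta(c)=0$. Also $M(t+1)\ge r(t)$, because the slopes are at most 1 and sum to $j$. Define
$$\sigma(t)=\max\Bigl\{\tau\le t:\sum_{v\in U(t)}\ell_v(\tau)^+\le\beta(t)\Bigr\}.$$
The maximum exists because the sum is continuous in $\tau$ and vanishes for very negative $\tau$. As $t$ increases, $U(t)$ shrinks and $\beta(t)$ grows, so $\sigma$ is nondecreasing. Set
$$q_v(t)=\begin{cases}\ell_v(\sigma(t))^+,&v\in U(t),\\ \ell_v(t),&v\in L\setminus U(t).\end{cases}$$
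In the second case, $\ell_v(t)=1-m_v(G_v-t)\ge0$. Thus each $q_v$ is nondecreasing, and $0\le q_v(t)\le\ell_v(t)^+\le z_v(t)$.

Let $P(t)=\sum_{v\in L}(q_v(t)-\ell_v(t))$. Only vertices in $U(t)$ contribute to this sum. We have
$$0\le P(t)\le M(t+1)-r(t).\tag{6}$$
The upper bound follows from (5) and the definition of $\sigma$. The lower bound is immediate if $\sigma(t)=t$. If $\sigma(t)<t$, then $\sum_{v\in U(t)}q_v(t)=\beta(t)$, so $P(t)=M(t+1)-r(t)\ge0$.

**Step 3: a two-parameter potential.** Call $(t,g)$ *admissible* if $g\ge c+1$ and $t\le g\le t+1$. This forces $t\ge c$. For an admissible pair, let $N(t,g)$ be a sum of independent Bernoulli variables indexed by $L$. The parameter of $v$ is 1 if $G_v\le g$, and $q_v(t)$ otherwise. In the latter case $q_v(t)<1$, since $t\le g<G_v$. Put
$$\bar a(t,g)=\Pr[N(t,g)<j],\qquad \Psi(t,g)=\mathbb E(j-N(t,g))^++\bar a(t,g)P(t),\qquad \psi(t,g)=\frac{\Psi(t,g)}{M(g)}.$$
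If $M(g)=0$, then $N(t,g)=|L|\ge j$, so $\bar a=\Psi=0$. In that case we set $\psi=0$.

The function $\bar a$ is nonincreasing in both arguments. Moreover $a\le\bar a$: in the experiment defining $a(t,g)$, all of $B$ is chosen, and each $v\in L$ is chosen with probability at least its parameter in $N(t,g)$.

We prove three facts about admissible pairs. Each is trivial when the relevant value of $M$ is zero.

**(a)** $\psi(t,t+1)\le\bar a(t,t+1)$.

We always have $j-N(t,t+1)\le r(t)$. By (6),
$$\Psi(t,t+1)\le\bar a(t,t+1)\,(r(t)+P(t))\le\bar a(t,t+1)\,M(t+1).$$

**(b)** If $t\le u$, then $\psi(t,g)-\psi(u,g)\ge\int_t^u\bar a(\tau,g)\,d\tau$.

Let $Q=\sum_{G_v>g}(q_v(u)-q_v(t))$. A vertex with $G_v\le g$ contributes to neither $P(t)$ nor $P(u)$. Hence $P(u)-P(t)=Q-M(g)(u-t)$. By (3), the bound $P\ge0$ and the monotonicity of $\bar a$,
$$\Psi(t,g)-\Psi(u,g)\ge\bar a(u,g)\bigl(Q+P(t)-P(u)\bigr)=\bar a(u,g)\,M(g)\,(u-t).$$
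Apply this on finer and finer subdivisions of $[t,u]$.

**(c)** Suppose $\kappa\in[0,1]$ and $G_v-t\ge\kappa$ whenever $g<G_v\le t+1$. Then $\psi(t,g)\ge\kappa\,\psi(t,t+1)$.

Passing from $(t,g)$ to $(t,t+1)$ raises the parameter of each such vertex by $1-\ell_v(t)=m_v(G_v-t)\ge\kappa m_v$. By (3) and (a),
$$\Psi(t,g)\ge\Psi(t,t+1)+\kappa\,\bar a(t,t+1)\bigl(M(g)-M(t+1)\bigr)\ge\kappa\,\psi(t,t+1)\,M(g).$$

**Step 4: the range $t\ge c$.** Define $\varphi(t)=\psi(t,t+1)$. First suppose that $t\le u\le t+1$ and that no $G_v$ lies in the open interval $(t+1,u+1)$. Fact (b), followed by (c) with $\kappa=1$, gives
$$\varphi(t)\ge\psi(u,t+1)+(u-t)\bar a(u,t+1)\ge\varphi(u)+(u-t)\bar a(u,u+1).$$
By subdivision and the monotonicity of $\bar a$, the inequality between the outer terms holds for all $c\le t\le u$. This proves (E1). Together with (a), it also proves (4).

Now take any $u\in[t,t+1]$ and put $d=u-t$. Fact (b), followed by (c) with $\kappa=1-d$, gives
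$$\varphi(t)\ge\int_t^u\bar a(\tau,t+1)\,d\tau+(1-d)\varphi(u).$$
Taking $d=1$ proves (E2). Adding the inequality $\varphi(t)\ge(1+d)\varphi(u)$ from (4) proves (E3).

**Step 5: the range $0\le t<c$.** Define $\varphi(t)=1+c-t$. Then $\varphi(0)\le1+c$, which also holds when $c=0$ by (4). Property (E2) is immediate. Since $\varphi(c)\le1$, we have $\varphi(t)-\varphi(u)\ge u-t$ for $t\le u\le c$. This gives (E1), after splitting the interval at $c$ if necessary. It also gives (E3) when $u\le c$.

Finally, suppose $t<c<u\le t+1$. By (4),
$$\varphi(u)\le\frac1{1+u-c}\le1-\frac{u-c}2.$$
Hence $\varphi(t)-\varphi(u)\ge(u-t)/2$, which gives (E3). $\square$

## 5. Proof of Proposition 2

Suppose that some round makes the price nonpositive. That round has $h_i>\Pi_i/2$, whereas the first round has $h_i=\Pi_i/2$.

Renumber the rounds so that the last round with $h_i=\Pi_i/2$ is round $-1$, and the failing round is $J\ge0$. Write $\hat h=h_{-1}$. Then
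$$\Pi_{-1}=2\hat h,\qquad A_{-1}\le\hat h,\qquad\Pi_0=(2-\delta)\hat h,\qquad\Pi_J>0\ge\Pi_{J+1},$$
$$h_i=A_i>\Pi_i/2\qquad(0\le i\le J).\tag{7}$$

### 5.1 Continuous time

Put $u_i=i\delta$. On $[u_i,u_{i+1})$ let $h(u)=h_i$, and interpolate the price linearly:
$$\Pi(u)=\Pi_i-h_i(u-u_i)=h_i(g_i-u),\qquad\text{where }g_i=u_i+\Pi_i/h_i.$$
The function $\Pi$ is convex on $[u_{-1},u_{J+1}]$. Throughout that interval, for each $i$,
$$\Pi(u)\ge h_i(g_i-u).\tag{8}$$
Since $g_i=u_{i+1}+\Pi_{i+1}/h_i$, we also have
$$2-\delta=g_{-1}\le g_0\le\dots\le g_J\le u_{J+1}.$$

Let $i^*$ be the first $i\ge0$ with $\Pi_{i+1}\le\frac35h_i$. It exists because $J$ qualifies. Write $h^*=h_{i^*}$. Then $\Pi_{i^*}>\frac35h^*$, so there is $u^*\in(u_{i^*},u_{i^*+1}]$ with $\Pi(u^*)=\frac35h^*$. Define the horizon
$$H=g_{i^*}=u^*+\tfrac35\le g_J.$$
By (7), $\Pi'\le-\Pi/2$ almost everywhere on $[0,H]$. Therefore
$$\Pi(H)\le\tfrac35\exp(-0.3)\,h^*\le\frac{0.6}{1.3}\,h^*<0.47\,h^*.\tag{9}$$
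We will obtain a contradiction by proving $\Pi(H)\ge0.49\,h^*$.

### 5.2 Applying Lemma 4

For $u\in[u_i,u_{i+1})\cap[0,H)$, let
$$X_v(u)=x_v(s_{i-1}),\qquad Y_e(u)=y_e(s_{i-1}).$$
For $u\ge H$, let $X_v(u)=Y_e(u)=1$. As before, $z_v(t)=\int_0^tX_v$.

Let $R_i=\{v:\alpha_v\le F^i_v\}$, and condition on $R_{-1}=R$. For each edge with $|e\cap R|<k_e$, apply Lemma 4 to $e\setminus R$, with requirement $k_e-|e\cap R|$ and with $Y=Y_e$. Condition (2) follows from (KC). Call the resulting functions $a_{e,R}$ and $\varphi_{e,R}$. For edges already covered by $R$, set both functions to zero. Define
$$\mathcal A(t,g)=\sum_e w_e\,\mathbb E_R\,a_{e,R}(t,g),\qquad\Phi(t)=\sum_e w_e\,\mathbb E_R\,\varphi_{e,R}(t).$$
By linearity, $\Phi$ and $\mathcal A$ satisfy (E1)–(E3), and
$$\Phi(0)\le A_{-1}+\int_0^H\sum_e w_e(1-Y_e(u))\,du.\tag{10}$$

**Lemma 5.** *If $0\le i\le J$, $0\le t\le u_{i+1}$ and $t\le g\le\min\{g_i,H\}$, then $\mathcal A(t,g)\ge h_i$.*

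*Proof.* By (7), $h_i$ is the expected weight left uncovered by $R_i$. Conditional on $R_{-1}=R$, the vertices outside $R$ belong to $R_i$ independently, with probabilities
$$\frac{F^i_v-F^{-1}_v}{1-F^{-1}_v}.$$
It suffices to show that these dominate the probabilities in the definition of $a_{e,R}(t,g)$. This is clear if $F_v^i=1$.

Suppose $F^i_v<1$. Then $v$ has not been bought, and none of its sampling increments was truncated. Its conditional probability is at least
$$F^i_v-F^{-1}_v=\delta\sum_{r=-1}^{i-1}x_v(s_r)\ge z_v(\min\{u_{i+1},H\})\ge z_v(t).\tag{11}$$
It remains to show that $z_v(g)<1$. For $g\le u_i$ this follows from (11), so assume $g>u_i$.

Consider $u\in[u_i,g)\cap[u_r,u_{r+1})$. The increment $x_v(s)-x_v(s-1)$ contributes to $X_v(u)$ only if $s\le s_{r-1}$. In that case, (1) and (8) give
$$C\,O(s-1)>\Pi_{r-1}\ge\Pi(u)\ge h_i(g_i-u).$$
Also $\Pi_i\ge h_i(g_i-u)>0$. Within $[u_i,g)$, this increment therefore contributes for a total time of at most $\min\{\Pi_i,C\,O(s-1)\}/h_i$. Summing over $s$ and using (11),
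$$z_v(g)=z_v(u_i)+\int_{u_i}^gX_v\le F^i_v+\frac{b_v(\Pi_i)}{h_i}<1.$$
The last inequality holds because the buying loop of round $i$ ended without buying $v$. $\square$

### 5.3 A nonincreasing potential

A *state* is a pair $(i,u)$ with $0\le i\le i^*$ and $u_i\le u\le\min\{u_{i+1},u^*\}$. We order states lexicographically. For a state, define
$$\gamma=\frac{\Pi(u)}{h_i}=g_i-u,\qquad d=(1-\gamma)^+,\qquad t=u-d=\min\{u,g_i-1\}.$$
Here $\gamma\in[\frac35,2]$ is the lookahead that the price pays for, and $d$ is its shortfall from 1. Note that $t\ge0$ and $t+1\le g_i\le H$. Let $\eta(\gamma)=(2-\gamma)^2/8$, and put
$$K(i,u)=\Phi(t)+\int_0^u\Bigl(\frac{h(\tau)}2+\frac{\Pi(\tau)}4\Bigr)d\tau+h_i\bigl(\eta(\gamma)-d\bigr).$$

**Lemma 6.** *$K$ is nonincreasing along the states.*

*Proof.* **Within a round.** Here $\gamma$ decreases at rate 1. Except at $\gamma=1$, the derivative of $K-\Phi(t)$ with respect to $u$ is
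$$h_i\Bigl(\frac{2+\gamma}4+\frac{2-\gamma}4-\mathbf 1[\gamma<1]\Bigr)=h_i\,\mathbf 1[\gamma>1].$$
This is $h_i$ times the derivative of $t$. When $t$ increases to $t'$, the quantity $K-\Phi(t)$ therefore increases by $h_i(t'-t)$. By (E1) and Lemma 5, $\Phi$ decreases by at least as much.

**Between rounds.** Consider the passage from $(i,u_{i+1})$ to $(i+1,u_{i+1})$, where $i<i^*$. Write $h=h_i$, $h'=h_{i+1}$ and $p=\Pi_{i+1}$, and use primes for the second state. Then
$$p=h\gamma=h'\gamma',\qquad h'\le h,\qquad\tfrac35\le\gamma\le\gamma'\le2,\qquad t'-t=d-d'.$$
The change in $K$ is
$$\Delta K=-\bigl(\Phi(t)-\Phi(t')\bigr)+hd-h'd'-\bigl(h\eta(\gamma)-h'\eta(\gamma')\bigr).$$

*Case 1: $\gamma\ge1$ or $\gamma'\le\frac43$.* Since $h\eta(\gamma)=h/2-p/2+p^2/(8h)$,
$$h\eta(\gamma)-h'\eta(\gamma')=(h-h')\,\frac{4-\gamma\gamma'}8.$$
By (E1) and Lemma 5 for round $i+1$, we have $\Phi(t)-\Phi(t')\ge h'(d-d')$. Hence
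$$\Delta K\le(h-h')\Bigl(d-\frac{4-\gamma\gamma'}8\Bigr).$$
If $\gamma\ge1$, then $d=0$ and the last factor is nonpositive. Otherwise $\gamma'\le\frac43$, and that factor is at most
$$1-\gamma-\frac12+\frac\gamma6=\frac12-\frac56\gamma\le0.$$

*Case 2: $\gamma<1$ and $\gamma'>\frac43$.* Now $d'=0$, $t'=u_{i+1}$ and $t+1=g_i$. By (E3) and Lemma 5 for round $i$,
$$\Phi(t)-\Phi(t')\ge\frac d2\,\mathcal A(u_{i+1},g_i)\ge\frac{hd}2.$$
Since $\eta(\gamma)-d/2=\gamma^2/8$,
$$\Delta K\le-\frac{h\gamma^2}8+h'\eta(\gamma')=\frac p8\Bigl(\frac{(2-\gamma')^2}{\gamma'}-\gamma\Bigr)\le\frac p8\Bigl(\frac13-\frac35\Bigr)<0.\qquad\square$$

### 5.4 The two endpoints

Write $I=\int_0^H\Pi(u)\,du$.

**The first state.** Extend $\Pi$ by the constant $\Pi_{-1}$ to the left of $u_{-1}$. For $u\in[u_i,u_{i+1})\cap[0,H)$,
$$\sum_e w_e(1-Y_e(u))=O(s_{i-1})\le\frac{\Pi_{i-1}}C\le\frac{\Pi(u-2\delta)}C.$$
Thus (10) gives
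$$\Phi(0)\le\hat h+\frac{4\delta\hat h+I}C\le(1+\delta)\hat h+\Bigl(\frac14-\delta\Bigr)I.$$
We have $H\ge2-\delta$ and $\delta\le1/36$. So (8), with $i=-1$, gives
$$I\ge\hat h(2-\delta)^2/2\ge1.9\,\hat h.$$
At the state $(0,0)$ we have $\gamma\ge2-\delta$. Hence $d=t=0$ and $h_0\eta(\gamma)\le\hat h\delta^2/8$. Consequently,
$$K(0,0)\le\frac I4+\Bigl(1-0.9\,\delta+\frac{\delta^2}8\Bigr)\hat h\le\frac I4+\Bigl(1-\frac\delta2\Bigr)\hat h=\frac I4+\frac{\Pi_0}2.\tag{12}$$

**The last state.** At $(i^*,u^*)$ we have $\gamma=\frac35$, $d=\frac25$, $t=H-1$ and $\eta(\gamma)=0.245$.

For $\tau\in[H-1,u^*]$, Lemma 5 for round $i^*$ gives $\mathcal A(\tau,H)\ge h^*$. For $\tau\in(u^*,H)$, Lemma 5 for the round containing $\tau$ gives $\mathcal A(\tau,H)\ge h(\tau)$. By (E2) and the bound $h\ge\Pi/2$,
$$\Phi(H-1)\ge\frac25h^*+\int_{u^*}^Hh\ \ge\ \frac25h^*+\int_{u^*}^H\Bigl(\frac h2+\frac\Pi4\Bigr).$$
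Since $\int_0^Hh=\Pi_0-\Pi(H)$, it follows that
$$K(i^*,u^*)\ge\frac{\Pi_0-\Pi(H)}2+\frac I4+0.245\,h^*.\tag{13}$$

Lemma 6, (12) and (13) imply $\Pi(H)\ge0.49\,h^*$, contradicting (9). This proves Proposition 2, and with it Theorem 1. $\blacksquare$
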